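# Near-critical planar random-cluster models are rotationally invariant

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the random-cluster model on $\mathbb Z^2$ with $1\le q\le4$, we prove that the correlation length becomes isotropic and the Wulff crystal becomes round as $p\nearrow p_c$. This settles a conjecture of Manolescu and Mohanarangan. More generally, every subsequential scaling limit of the model, critical or not, is rotationally invariant. We also show that the critical scaling limit determines the near-critical ones, so that the latter exist whenever the former does. The main new ingredient is a spectral gap: at criticality, all local observables act at large distances as multiples of a single one.

## 1. Introduction

Fix $q\in[1,4]$. Let $\phi_p$ be the infinite-volume random-cluster (FK) measure on $\mathbb Z^2$, let $p_c=\sqrt q/(1+\sqrt q)$, and write $\phi=\phi_{p_c}$. For $p<p_c$, the limit
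$$\tau_p(x)=\lim_{n\to\infty}-\tfrac1n\log\phi_p[0\leftrightarrow\lfloor nx\rfloor]$$
is a norm on $\mathbb R^2=\mathbb C$. The correlation length in direction $\theta$ is $\xi_p(\theta)=1/\tau_p(e^{i\theta})$. The point-to-half-plane length is given by $1/\zeta_p(\theta)=\min\{\tau_p(x):\langle x,e^{i\theta}\rangle\ge1\}$. The Wulff crystal is $\{y:\langle x,y\rangle\le\tau_p(x)\ \forall x\}$.

Manolescu and Mohanarangan [MM] proved that the self-dual model with $q>4$ becomes isotropic as $q\searrow4$. They conjectured the same for fixed $q\le4$ as $p\nearrow p_c$ [MM, §1.3]. Their method does not apply there, because the star–triangle relation fails off criticality. We prove the conjecture.

**Theorem 1.** *Let $q\in[1,4]$. As $p\nearrow p_c$, uniformly in $\theta_1,\theta_2$,*
$$\xi_p(\theta_1)/\xi_p(\theta_2)\to1\qquad\text{and}\qquad\zeta_p(\theta_1)/\zeta_p(\theta_2)\to1 .$$
*The Wulff crystal, rescaled to have area $\pi$, converges to the unit disc.*

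In particular, for the 3- and 4-state Potts models, the correlation length above $T_c$ and (by duality) the surface tension below $T_c$ become isotropic as $T\to T_c$.

Theorem 1 follows from a statement about the whole configuration. Scaling limits are taken in the compact Schramm–Smirnov space $\mathcal H$ of quad crossings (§2.4).

**Theorem 2.** *Let $N_k\to\infty$ and let $p_k\in(0,1)$ be arbitrary. Every subsequential limit of the law of $N_k^{-1}\omega$ under $\phi_{p_k}$ is invariant under all rotations.*

We in fact construct the near-critical limits from the critical one. Put $h(p)=\log\frac{p}{(1-p)\sqrt q}$. The normalisation $\alpha_N$ below is an explicit critical covariance, defined in (2.3).

**Theorem 3.** *Suppose that the law of $N_k^{-1}\omega$ under $\phi$ converges to $\mathbb P_0$, and that $h(p_k)N_k^2\alpha_{N_k}\to\lambda\in\mathbb R$.*

1. *The law of $N_k^{-1}\omega$ under $\phi_{p_k}$ converges. The limit $\mathbb P_\lambda$ depends only on $\mathbb P_0$ and $\lambda$, and is rotationally invariant.*
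2. *If the critical laws converge as $N\to\infty$ without passing to a subsequence, then $\alpha_{tN}/\alpha_N\to t^{-\iota}$ for some $\iota\in(0,2)$. The map $z\mapsto z/t$ then sends $\mathbb P_\lambda$ to $\mathbb P_{t^{2-\iota}\lambda}$.*

### Previous results

At $p=p_c$, rotational invariance is due to Duminil-Copin, Kozlowski, Krachun, Manolescu and Oulamara [DKKMO]. For general $q$, the near-critical regime was understood up to multiplicative constants, through the work of Kesten [Ke], Duminil-Copin and Manolescu [DM], and D'Alimonte and Manolescu [DAM].

Sharp near-critical statements were known for two models. For $q=2$, Theorem 1 follows from the exact solution (see [BD]), and Park [Pa] proved convergence of the massive fermionic observables. For site percolation on the triangular lattice, Garban, Pete and Schramm [GPS1, GPS2] constructed the near-critical limit, and Duminil-Copin [DC] deduced that the Wulff crystal becomes round. That construction flips pivotal points independently. For $q>1$, pivotal points do not govern the near-critical regime [DM].

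The critical loops converge to a conformal loop ensemble for $q=2$ [KS] and $q=4$ [ADHLM]. For general $q$, [LWZ] and the recent preprint [Ex] derive the thermal exponents from loop convergence. Exponents determine $\xi_p$ only up to factors $|p-p_c|^{o(1)}$, so they do not see isotropy. We use none of these convergence results. Theorem 3 turns any critical convergence theorem in $\mathcal H$ into a near-critical one.

### Outline

We want to replace the microscopic perturbation $h\sum_e\omega_e$ by a mesoscopic one that is built from crossing events and has no preferred direction. Critical rotational invariance can then be applied.

Section 3 bounds the long-range effect of a local observable. Sections 4 and 5 show that this effect is asymptotically of rank one, which justifies the replacement to first order in $h$. This plays the role of the ratio limit theorem of [GPS1]. Section 6 handles all orders at once: we restrict the perturbation to a Cantor set of almost full measure, on which renormalisation becomes an exact hierarchical recursion. Section 7 deduces Theorems 1 and 2.

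## 2. Preliminaries

Constants $c,C>0$ depend only on $q$ unless stated otherwise. We write $\Lambda_r(x)$ for the set of edges in $x+[-r,r]^2$, and $\Lambda_r=\Lambda_r(0)$. The edges of a set $S$ generate the $\sigma$-field $\mathcal F_S$. We write $\operatorname{osc}f=\sup f-\inf f$. Superscripts $0$ and $1$ on measures denote free and wired boundary conditions.

We use freely the FKG inequality, the domain Markov property and comparison between boundary conditions [Gr]. They remain valid after conditioning on the states of some edges. For increasing $f,g$, both terms in the law of total covariance are therefore nonnegative, so
$$\operatorname{Cov}_\mu(f,g)\ge\mu[\operatorname{Cov}_\mu(f,g\mid\mathcal F_S)],\qquad \operatorname{Cov}_\mu(f,g)\ge\operatorname{Cov}_\mu(f,\mu[g\mid\mathcal F_S]).\tag{2.1}$$
For finitely supported $\mathbf h=(h_e)$, let $\phi_{\mathbf h}\propto e^{\sum h_e\omega_e}\phi$. This is the FK measure whose edge weights satisfy $h(p_e)=h_e$.

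### 2.1 Results we use

Let $L(p)$ be the characteristic length of [DM]: the first scale at which the probability of crossing a square leaves $[\delta,1-\delta]$, for a fixed small $\delta$. Let $\mathrm{arm}_4(r,R)$ be the critical probability of four alternating arms across $\Lambda_R\setminus\Lambda_r$. For an edge $e$ at the origin, set
$$\Delta(R)=\phi^1_{\Lambda_R}[\omega_e]-\phi^0_{\Lambda_R}[\omega_e]\quad(q>1),\qquad\Delta(R)=\mathrm{arm}_4(1,R)\quad(q=1).$$
Write $\Delta(r,R)=\Delta(R)/\Delta(r)$.

**(A) RSW** [DM, Thm 2.1]. For $n\le L(p)$, a $\rho n\times n$ rectangle is crossed with probability in $[c,1-c]$, whatever the boundary conditions at distance $\eta n$. Here $c=c(\rho,\eta)$. As usual, this produces open or dual paths along any prescribed tube at scales $O(L(p))$.

**(B) Mixing rate** [DM, Thm 1.6 and Prop. 1.8], combined with quasi-multiplicativity of alternating arm events. For $1\le r\le R$,
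$$c(r/R)^{2-c}\le\Delta(r,R)\le C(r/R)^c .$$
If $q>1$, then $\mathrm{arm}_4(r,R)\le C(r/R)^c\Delta(r,R)$. Moreover, for $R\ge4r$, $A\in\mathcal F_{\Lambda_r}$ and $B\in\mathcal F_{\Lambda_R^c}$,
$$|\phi[A\cap B]-\phi[A]\phi[B]|\le C\Delta(r,R)\,\phi[A]\phi[B].$$
If $q=1$, then $\mathrm{arm}_4(r,R)\asymp\Delta(r,R)$. An edge in the bulk of a rectangle of size $R$ is then pivotal for its crossing with probability $\asymp\Delta(R)$.

**(C) Scaling relations** [DM, Thm 1.3 and §1.4]. For $p\neq p_c$ near $p_c$, we have $|h(p)|L(p)^2\Delta(L(p))\asymp1$. If also $p<p_c$, then $\tau_p(x)\asymp|x|/L(p)$.

For $q=1$, statements (A)–(C) are classical [Ke, KSZ, No].

**(D) Critical rotational invariance** [DKKMO, Thm 1.2]. For each $\theta$, the distance between the laws on $\mathcal H$ of $N^{-1}\omega$ and $e^{i\theta}N^{-1}\omega$ under $\phi$ tends to $0$ as $N\to\infty$.

### 2.2 Mixing up to constants

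**Lemma 2.1.** *Let $D\subset D^+$ be rectangles. Suppose that open and dual circuits around $D$ in $D^+\setminus D$ each have probability at least $1/\kappa$ under all boundary conditions. Then the laws on $D$ under any two boundary conditions on $D^+$ have density at most $\kappa^2$ with respect to each other.*

*Proof.* Conditioning on the outermost circuit gives $\mu^0[E]\ge\mu^1[E]/\kappa$ for increasing $E\in\mathcal F_D$, and $\mu^1[E]\ge\mu^0[E]/\kappa$ for decreasing $E$. For any boundary condition, the density on $D$ with respect to $\mu^0$ is increasing. It lies between its values at the all-closed and all-open configurations, hence in $[1/\kappa,\kappa]$. ∎

Thus events in $D$ and events outside $D^+$ are independent up to a factor $\kappa^2$. We call this *mixing*. If the margin around $D$ is $\eta$ times its diameter, then (A) and FKG give $\kappa\le e^{C/\eta}$.

### 2.3 Partitions

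For a finite edge set $B$, let $\pi_B$ be the partition of the boundary vertices of $B$ induced by open paths in $B$. We write $\pi\le\pi'$ if $\pi'$ is coarser than $\pi$. Let $\mathcal G_B=\sigma(\pi_B,\mathcal F_{B^c})$. Note that $\mathcal G_{B'}\subset\mathcal G_B$ when $B\subset B'$.

The number of clusters is the number of interior clusters of $B$, plus a function of $\pi_B$ and the exterior. Hence **$\mathcal F_B$ and $\mathcal G_B$ are conditionally independent given $\pi_B$.** Writing $\Pi_Bf=\mu[f\mid\pi_B]$, we get
$$\mu[f\psi]=\mu[(\Pi_Bf)\,\psi]\qquad(f\in\mathcal F_B,\ \psi\in\mathcal G_B).\tag{2.2}$$
Here $f\in\mathcal F$ means that $f$ is bounded and $\mathcal F$-measurable.

For $B=\Lambda_r$ we write $\pi_r,\mathcal F_r,\mathcal G_r,\Pi_r$. For $\psi\in\mathcal G_R$ and $r\le R$, put
$$\psi_r=\phi[\psi\mid\mathcal F_r].$$
This is a function of $\pi_r$. It is increasing in $\pi_r$ if $\psi$ is increasing in $\pi_R$ and in the exterior edges.

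### 2.4 The space $\mathcal H$

We follow [SS]. A quad is an embedding of $[0,1]^2$ in the plane. Write $Q'<Q$ if every crossing of any quad near $Q$ contains a crossing of any quad near $Q'$. A configuration is identified with the set of quads it crosses.

The space $\mathcal H$ of closed sets of quads that are hereditary for $<$ is compact and metrisable. In it, $S_k\to S$ if and only if, whenever $Q'<Q$:

- $Q\in S$ implies $Q'\in S_k$ for all large $k$;
- $Q\in S_k$ for infinitely many $k$ implies $Q'\in S$.

The event that a given quad is crossed is closed.

Suppose we change a configuration inside disjoint blocks of diameter at most $\rho$, keeping their partitions. Then every open path is replaced by one within distance $\rho$. With compactness, this gives the following.

**(H)** *For $X\in C(\mathcal H)$ and $\varepsilon>0$ there is $\rho>0$ such that $X$ changes by at most $\varepsilon$ under any such modification, and under any modification outside the disc of radius $1/\rho$.*

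### 2.5 An isotropic observable

For $t\in[0,1]$, let $D_t=[-5-t,5+t]\times[2+t,5-t]$. A *frame at scale $s$* consists of the four rectangles $se^{i\theta}i^kD_t$, $k=0,\dots,3$. Each can be crossed lengthwise or widthwise. Let $Z$ be the number of these eight events that occur.

Define $G^s$ as the average of $Z$ over $\theta\in[0,2\pi]$ and $t\in[0,1]$. If $q=1$, add the average of the indicator that $se^{i\theta}([-2-t,2+t]\times[-3+t,3-t])$ is crossed in direction $e^{i\theta}$. Let $G^s_x$ be the translate of $G^s$ by $x$.

The function $G^s$ is increasing, invariant under rotations, and takes values in $[0,9]$. On the lattice, $G^s\in\mathcal F_{10s}\cap\mathcal G_s$. Each family of quads above is strictly monotone in $t$ for the order $<$. Hence $G^s_x(S)$ is jointly continuous in $(x,S)\in\mathbb C\times\mathcal H$.

**Lemma 2.2.** *Let $Z$ belong to a frame at a large scale $s$.*

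*(a) Let $\mu$ be $\phi$ conditioned on the states of some edges in $\Lambda_s$. If $\psi$ is an increasing function of $\pi_{10s}$, then $\operatorname{Cov}_\mu(\psi,Z)\ge c\operatorname{osc}\psi_s$.*

*(b) Allow conditioning outside $\Lambda_{10s}$ as well. Let $w$ be an increasing function of the edges of $\Lambda_s$ and of the partition of $\partial\Lambda_s$ induced by the exterior. Let $w^1,w^0$ be its expectations under wired and free boundary conditions on $\Lambda_{10s}$, keeping the conditioning in $\Lambda_s$. Then $\operatorname{Cov}_\mu(w,Z)\ge c(w^1-w^0)$.*

*Proof.* Let $Y$ be the event that all four lengthwise crossings occur, and $Y^*$ the event that no widthwise crossing occurs. Both have probability at least $c$, and $Z-1_Y+1_{Y^*}$ is increasing. By FKG,
$$\operatorname{Cov}_\mu(\psi,Z)\ge\operatorname{Cov}_\mu(\psi,1_Y-1_{Y^*})\ge c\,\big(\mu[\psi\mid Y]-\mu[\psi\mid Y^*]\big).$$
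On $Y$ there is an open circuit around $\Lambda_s$. Condition on the innermost one and on its interior. The conditional expectation of $\psi$ is the same as if the whole interior were open, so it is at least $\max\psi_s$. By FKG, conditioning further on $Y$ only increases it. Thus $\mu[\psi\mid Y]\ge\max\psi_s$. Dual circuits give $\mu[\psi\mid Y^*]\le\min\psi_s$.

For (b), use outermost circuits instead. ∎

Let $\mathsf e_x=\omega_{\{x,x+1\}}+\omega_{\{x,x+i\}}$, and define
$$m(\psi)=\operatorname{Cov}_\phi(\mathsf e_0,\psi),\qquad\alpha_N=m(G^N).\tag{2.3}$$
For large $N$ we have $\alpha_N\ge c\Delta(N)$. This follows from Lemma 2.2(b) if $q>1$, and from the pivotality estimate in (B) if $q=1$. Lemma 3.1 below gives the matching upper bound, so $\alpha_N\asymp\Delta(N)$.

## 3. The long-range effect of a local observable

Let $\delta_\mu(r,R)$ be the supremum of $\operatorname{osc}\mu[\psi\mid\mathcal F_{\Lambda_r(x)}]$ over all vertices $x$ and all $\psi\in\mathcal G_{\Lambda_R(x)}$ with values in $[0,1]$. It increases in $r$ and decreases in $R$.

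Let $f\in\mathcal F_{\Lambda_r(x)}$ have mean zero and let $B\supset\Lambda_R(x)$. Testing against the sign of $\Pi_Bf$ gives
$$\|\Pi_Bf\|_{L^1(\mu)}\le\delta_\mu(r,R)\,\|f\|_{L^1(\mu)}.\tag{3.1}$$

**Lemma 3.1.** *We have $\delta_\phi(r,R)\le C\Delta(r,R)$.*

*Proof.* We may assume $R\ge8r$. Let $\psi^{(s)}$ be $\psi$ evaluated after closing all edges of $\Lambda_s$. Unless four alternating arms cross $\Lambda_R\setminus\Lambda_s$, the value of $\psi$ does not depend on the edges in $\Lambda_s$.

Let $s$ run over $4r,8r,\dots,s_*$, where $s_*\in(R/2,R]$, and write
$$\psi=(\psi-\psi^{(4r)})+\sum_{s<s_*}(\psi^{(s)}-\psi^{(2s)})+\psi^{(s_*)}.$$
By mixing, the first term contributes at most $C\,\mathrm{arm}_4(4r,R)\le C\Delta(r,R)$ to $\operatorname{osc}\psi_r$.

The term of index $s$ belongs to $\mathcal F_{\Lambda_s^c}$, so it contributes nothing if $q=1$. If $q>1$, its $L^1$ norm is at most $C(s/R)^c\Delta(s,R)$. By (B) it contributes at most $C\Delta(r,s)(s/R)^c\Delta(s,R)$. The same holds for the last term. Summing over $s$ proves the lemma. ∎

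We extend this to inhomogeneous weights by a bootstrap in the spirit of [Ke, DM].

**Lemma 3.2.** *For each $A$ there is $c_A>0$ such that the following holds for large $N$. If $\sup_e|h_e|\le h:=A/(N^2\Delta(N))$, then $\delta_{\phi_{\mathbf h}}(r,R)\le C\Delta(r,R)$ for $1\le r\le R\le c_AN$.*

*Proof.* By (B), (C) and monotonicity in the edge weights, all these measures satisfy RSW and mixing up to scale $c_AN$, with constants independent of $A$.

Let $K(\rho)$ be the supremum of $\delta_{\phi_{\mathbf h}}(r,R)/\Delta(r,R)$ over such $\mathbf h$ and over $r\le R\le\rho$. Then $K(1)=1$ and $K(2\rho)\le CK(\rho)$. We claim that
$$K(\rho)\le C+Ch\rho^2\Delta(\rho)K(\rho)^3.\tag{3.2}$$
Since $h\rho^2\Delta(\rho)\le CA(\rho/N)^c$, the lemma follows from (3.2) by induction over dyadic $\rho$, once $c_A$ is small.

To prove (3.2), write $K=K(\rho)$. We may assume $x=0$, $r\ge100$ and $100r\le R\le\rho$. Fix $\psi\in\mathcal G_R$ with values in $[0,1]$. Let $\mu_t$ be obtained from $\phi_{\mathbf h}$ by multiplying $h_e$ by $t\in[0,1]$ for $e\in U=\Lambda_{R/4}\setminus\Lambda_{4r}$.

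*The value at $t=0$.* Put $\hat\psi=\mu_0[\psi\mid\mathcal F_{R/8}]$. Let $W$ be the tilt outside $\Lambda_{R/4}$, and let $v=\phi[W\mid\mathcal F_{R/8}]/\phi[W]$. Both $\hat\psi$ and $v$ are functions of $\pi_{R/8}$, and $c\le v\le C$ by mixing. We have
$$\mu_0[\psi\mid\mathcal F_{4r}]=\phi[v\hat\psi\mid\mathcal F_{4r}]\,/\,\phi[v\mid\mathcal F_{4r}].$$
Lemma 3.1 therefore gives $\operatorname{osc}\mu_0[\psi\mid\mathcal F_r]\le C\Delta(r,R)$.

*The derivative.* We have
$$\tfrac d{dt}\mu_t[\psi\mid\mathcal F_r]=\sum_{e\in U}h_e\operatorname{Cov}_{\mu_t}(\psi,\omega_e\mid\mathcal F_r).$$
Let $e$ be at sup-distance $u$ from the origin, and let $B$ be the box of radius $u/8$ around $e$. Set
$$f=\Pi_B\omega_e-\mu_t[\omega_e],\qquad g=\mu_t[\psi\mid\mathcal F_{2u}]-\mu_t[\psi].$$
Then $\mu_t|f|\le CK\Delta(u)$ by (3.1), and $|g|\le CK\Delta(u,R)$. As $g$ is a function of $\pi_{2u}$, (2.2) gives
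$$\operatorname{Cov}_{\mu_t}(\psi,\omega_e\mid\mathcal F_r)=\mu_t[fg\mid\mathcal F_r]-\mu_t[f\mid\mathcal F_r]\,\mu_t[g\mid\mathcal F_r].$$

The function $\mu_t[fg\mid\mathcal F_{u/2}]$ depends only on $\pi_{u/2}$. By mixing it is bounded by $CK^2\Delta(u)\Delta(u,R)$. So the first term has oscillation at most $CK^3\Delta(u)\Delta(r,R)$. The second term is bounded by $CK\Delta(u)\cdot K\Delta(r,R)$.

Finally, (B) gives $\sum_{u\le R}u\Delta(u)\le CR^2\Delta(R)\le C\rho^2\Delta(\rho)$. Summing over $e$ and integrating in $t$ proves (3.2). ∎

## 4. Strict positivity

In this section and the next, the model is critical. The following proposition says that an increase of $\pi_r$ that is felt by $G^R$ is felt by every increasing function that is sensitive to $\Lambda_r$.

**Proposition 4.1.** *For each $\varepsilon>0$ there is $c(\varepsilon)>0$ such that the following holds for large $r$ and $R=200r$. Let $\psi$ be an increasing function of $\pi_R$ with values in $[0,1]$ and $\operatorname{osc}\psi_r\ge\varepsilon$. Let $\pi\le\pi'$ be values of $\pi_r$ with $G^R_r(\pi')-G^R_r(\pi)\ge\varepsilon$. Then*
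$$\psi_r(\pi')-\psi_r(\pi)\ge c(\varepsilon).$$

### 4.1 Proof for $q>1$

We build an annulus through which the inside and the outside communicate by a single bit, and show that both sides are correlated with that bit. The geometry is inspired by the double flower domains and boosting pairs of [DM].

Let $\nu,\nu'$ be $\phi$ conditioned on configurations in $\Lambda_r$ that induce $\pi,\pi'$. We view them as measures on the exterior edges. The density $w=d\nu'/d\nu$ is an increasing function of the partition of $\partial\Lambda_r$ induced by the exterior. Since $\psi$ is increasing,
$$\psi_r(\pi')-\psi_r(\pi)\ge\operatorname{Cov}_\nu(w,\psi).$$
In the notation of Lemma 2.2(b) with $s=r$, mixing gives
$$c\le w^0\le\nu[w\mid\mathcal F_{\Lambda_{10r}^c}]\le w^1\le C.$$
As $G^R$ depends only on edges outside $\Lambda_R$, the hypothesis gives $\varepsilon\le\operatorname{Cov}_\nu(w,G^R)\le9(w^1-w^0)$. Also, $\operatorname{osc}\psi_{20r}\ge\operatorname{osc}\psi_r\ge\varepsilon$.

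**Step 0: accessible crossings.** Let $\mathcal C$ be a crossing event of a rectangle $Q$. Let $Q^+$ be an enlargement of $Q$, and let $S$ be a set of edges. Put
$$g=\phi^0_{Q^+}[\mathcal C\mid\mathcal F_{S\cap Q^+}].$$
We call the crossing *$\vartheta$-accessible given $S$* if $g\ge\vartheta$. In that case $\mathcal C$ has conditional probability at least $\vartheta$, given the edges of $S$ and any states of the edges outside $Q^+$.

For every boundary condition $\mathsf b$, with $\kappa$ as in Lemma 2.1,
$$\phi^{\mathsf b}_{Q^+}[\mathcal C,\ g<\vartheta]\le\phi^{\mathsf b}_{Q^+}\big[1_{\mathcal C}\,\phi^0_{Q^+}[g<\vartheta\mid\mathcal F_Q]\big]\le\kappa^2\phi^0_{Q^+}[\mathcal C,\ g<\vartheta]\le\kappa^2\vartheta.\tag{4.1}$$
The first inequality holds because $\{g<\vartheta\}$ is decreasing. The same definition and bound apply to dual crossings, with $\phi^1_{Q^+}$ in place of $\phi^0_{Q^+}$.

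**Step 1: an annulus with two crossing clusters.** Let $\mathbb A=\Lambda_{20r}\setminus\Lambda_{10r}$. Let $Q_1=[9r,21r]\times[-r,r]$, and let $Q_2,Q_3,Q_4$ be its successive rotations by $\pi/2$. Enlarge each by $r/2$. Let $H_0$ be the event that:

- $Q_1,Q_3$ are crossed lengthwise by open paths, and $Q_2,Q_4$ by dual paths;
- exactly two clusters of $\omega|_{\mathbb A}$ cross $\mathbb A$.

We show that $\nu[H_0]\ge c$. Put $\mathbb A'=\Lambda_{16r}\setminus\Lambda_{14r}$, $T_i=Q_i\cap\mathbb A'$ and $U=\mathbb A'\cup Q_2^+\cup Q_4^+$. Reveal all edges outside $U$. Reveal also the clusters of $\omega|_{\mathbb A}$ that meet $T_1\cup T_3$, together with the adjacent closed edges of $\mathbb A$. Consider the event that:

- $Q_1$ and $Q_3$ are crossed lengthwise;
- each of $T_1,T_3$ is surrounded by an open circuit within distance $2r$;
- the revealed clusters stay at distance at least $r$ from $Q_2^+\cup Q_4^+$.

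This event is determined by the revealed edges. It has probability at least $c$ by RSW, since dual crossings near the four diagonals confine the clusters.

On this event, the unrevealed edges are stochastically dominated by $\phi^1_U$. So with conditional probability at least $c$, no unrevealed open path crosses $\mathbb A'$, and $Q_2,Q_4$ have dual crossings. Every cluster crossing $\mathbb A$ then meets $T_1$ or $T_3$, and so contains one of the two circuits. The dual crossings separate these two clusters, so $H_0$ occurs.

Let $H\subset H_0$ be the event that, in addition, the four crossings are $\vartheta_0$-accessible both given $\Lambda_{20r}$ and given $\Lambda_{10r}^c$. By (4.1), $\nu[H]\ge c$ for a small constant $\vartheta_0$.

**Step 2: factorisation.** Fix a configuration in $\mathbb A$ with exactly two crossing clusters. Let $I$ be the event that they are connected in $\Lambda_{20r}$, and $O$ the event that they are connected in $\Lambda_{10r}^c$.

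The partition $\pi_{20r}$ is determined by $1_I$. Hence $\psi_{20r}=\beta_0+\beta1_I$, where $\beta_0,\beta\in\mathcal F_{\mathbb A}$ and $\beta\ge0$. Passing from $I^c$ to $I$ tilts the law outside $\Lambda_{20r}$ by $q^{1_O}$, and it increases $\psi$ pointwise. Computing the effect of this tilt, starting from either of the two laws, gives
$$\beta\ge\tfrac{q-1}q\operatorname{Cov}_\nu(\psi,1_O\mid\mathcal F_{20r}).$$
By (2.1),
$$\operatorname{Cov}_\nu(w,\psi\mid\mathcal F_{\mathbb A})\ge\beta\operatorname{Cov}_\nu(w,1_I\mid\mathcal F_{\mathbb A})\ge\beta\,\nu\big[\operatorname{Cov}_\nu(w,1_I\mid\mathcal F_{\Lambda_{10r}^c})\,\big|\,\mathcal F_{\mathbb A}\big].$$
Using (2.1) once more,
$$\operatorname{Cov}_\nu(w,\psi)\ge\tfrac{q-1}q\,\nu\Big[1_H\operatorname{Cov}_\nu(w,1_I\mid\mathcal F_{\Lambda_{10r}^c})\operatorname{Cov}_\nu(\psi,1_O\mid\mathcal F_{20r})\Big].\tag{4.2}$$

It remains to bound both conditional covariances below on $H$. We treat them together. Let $(\mu,v,E,s)$ be either
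$$\big(\nu[\,\cdot\mid\mathcal F_{\Lambda_{10r}^c}],\ w,\ I,\ r\big)\qquad\text{or}\qquad\big(\nu[\,\cdot\mid\mathcal F_{20r}],\ 1+\psi,\ O,\ 20r\big).$$
Put $\mu'=v\mu/\mu[v]$, which dominates $\mu$. Since $\mu[v]\asymp1$, we must show that $\mu'[E]-\mu[E]\ge c(\varepsilon)$.

In the first case $\mu'$ is an FK measure, and in the second $\mu'\le2\mu$. So mixing and (4.1) give upper bounds for $\mu'$ as well as for $\mu$.

**Step 3: a robust disagreement.** Let $\eta>0$ be small, and consider the axis-parallel frame at scale $s$ with parameter $t$. Each of its eight events $\mathcal C(D)$ has a harder version $\mathcal C(D')$ and an easier version $\mathcal C(D'')$, with parameters $t\pm\eta$.

Crossing probabilities are monotone in $t$. So we can choose $t\in[\eta,1-\eta]$ with $\phi[\mathcal C(D'')\setminus\mathcal C(D')]\le C\eta$ for all eight events. By mixing, the same bound holds for $\mu$ and $\mu'$.

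By Lemma 2.2, one of the eight events satisfies $\mu'[\mathcal C(D)]-\mu[\mathcal C(D)]\ge c\varepsilon$. Couple the restrictions $\sigma\le\sigma'$ of $\mu$ and $\mu'$ to the edges meeting $D$. Enlarge $D'$ and $D''$ by $\eta s/10$. Call the pair $(\sigma,\sigma')$ *good* if:

- the open crossing of $D'$ is $\vartheta$-accessible given $\sigma'$;
- the transverse dual crossing of $D''$ is $\vartheta$-accessible given $\sigma$.

With probability at least $c\varepsilon$, $\sigma'$ crosses $D$ and $\sigma$ does not. By (4.1), the pair is therefore good with probability at least $c\varepsilon-C\eta-C_\eta\vartheta$. Choose $\eta$, and then $\vartheta$, so that this is at least $c\varepsilon/2$.

**Step 4: transporting the disagreement.** Fix a good pair. The rectangle $D'$ protrudes by $\eta s$ from two opposite sides of $D$, and $D''$ protrudes from the other two.

In the unconditioned region outside $D$, choose four disjoint tubes of width $c\eta s$ and length at most $Cs$. Two of them join the protruding ends of $D'$ to the ends of $Q_1,Q_3$ that protrude from $\mathbb A$. The other two join the ends of $D''$ to those of $Q_2,Q_4$. This is possible because the two types alternate both around $D$ and around $\mathbb A$.

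Let $V$ consist of the undetermined edges in the first two tubes and in the enlargements of $D',Q_1,Q_3$. Define $V^*$ in the same way from the other two tubes and $D'',Q_2,Q_4$. The tubes can be chosen so that $V\cap V^*=\emptyset$.

Let $\mathcal P$ be the event that $D',Q_1,Q_3$ are crossed, and that in the first two tubes there are open paths joining transversal open crossings of the protruding ends. Let $\mathcal P^*$ be its dual analogue. Then $\mathcal P\subset E$ and $\mathcal P^*\subset E^c$.

By accessibility, RSW and FKG, the event $\mathcal P$ has probability at least $c(\varepsilon)$ given $\sigma'$ and any states of the undetermined edges outside $V$. The same holds for $\mathcal P^*$, given $\sigma$ and any states outside $V^*$.

Couple $\omega\sim\mu[\,\cdot\mid\sigma]$ and $\omega'\sim\mu[\,\cdot\mid\sigma']$ monotonically, sampling $V$ first. With probability at least $c(\varepsilon)^2$ we have both $\omega'\in\mathcal P$ and $\omega\in\mathcal P^*$. Hence
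$$\mu[E\mid\sigma']-\mu[E\mid\sigma]\ge c(\varepsilon)^2$$
for good pairs. For all other pairs this difference is nonnegative. Also, $\mu'[E\mid\sigma']\ge\mu[E\mid\sigma']$ by FKG. Averaging over the pair gives $\mu'[E]-\mu[E]\ge c'(\varepsilon)$. By (4.2), the proof is complete. ∎

### 4.2 Proof for $q=1$

Explore the interfaces that start on $\partial\Lambda_r$, outwards, until they return or reach $\partial\Lambda_{2r}$. Explore those that start on $\partial\Lambda_{8r}$, inwards, until they return or reach $\Lambda_{4r}$. Let $U$ be the unexplored region containing $\Lambda_{4r}\setminus\Lambda_{2r}$, and reveal all edges outside $U\cup\Lambda_r$. The inner and outer revealed data are independent.

Each boundary component of $U$ is either a circuit or consists of alternating open and dual arcs, called petals. For small $\eta=\eta(\varepsilon)$, the endpoints of the petals are $\eta r$ apart with probability at least $1-\varepsilon/100$. This is the standard separation estimate (see [DM, Lemma 3.2]): two close endpoints force three arms in a half-plane.

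*Inner side.* With probability at least $\varepsilon/9$, two open petals are connected on the inner side of $U$ when $\pi_r=\pi'$, but not when $\pi_r=\pi$. Indeed, when there are no such petals, $G^R$ takes the same value for $\pi$ and $\pi'$. When $\pi_r=\pi$, these two open petals are separated by a dual path joining two dual petals.

*Outer side.* Let $P_1,\dots,P_n$ be the outer open petals in cyclic order, and let $P_j^*$ be the dual petal after $P_j$. Given the outer data, $\psi$ is an increasing function of the partition of the $P_j$ induced from inside.

Let $\psi^{[j]}$ be its value when $P_1,\dots,P_j$ are joined and the other petals are singletons. The mean of $\psi^{[n]}-\psi^{[1]}$ (taken to be $0$ if $n=0$) is at least $\operatorname{osc}\psi_r\ge\varepsilon$. Separation implies $n\le C/\eta$. So with probability at least $\varepsilon/4$, the petals are separated and $\psi^{[j+1]}-\psi^{[j]}\ge c\varepsilon\eta$ for some $j$.

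*Gluing.* Suppose both sides are separated and as just described. By RSW in disjoint tubes of $U$, the following happens with probability at least $c(\eta)$:

- $P_1,\dots,P_j$ are joined to one of the two inner open petals, and $P_{j+1}$ to the other;
- $P_j^*$ is joined by a dual path to one of the two inner dual petals, and $P_{j+1}^*,\dots,P_n^*$ to the other.

On this event $\psi\ge\psi^{[j+1]}$ if $\pi_r=\pi'$, and $\psi\le\psi^{[j]}$ if $\pi_r=\pi$. Off this event the difference is nonnegative. Taking expectations proves the proposition. ∎

## 5. The spectral gap

For $\psi\in\mathcal G_R$ and $r\le R$, put
$$\|\psi\|_{(r)}=\Delta(r)\operatorname{osc}\psi_r .$$
Let $\chi^R=G^R/\alpha_R$, so that $m(\chi^R)=1$. Note that $m(\psi_r)=m(\psi)$. By Lemma 3.1 there is $C_1$ such that, for $r'\le r\le R$,
$$\|\psi\|_{(r')}\le C_1\|\psi\|_{(r)},\qquad|m(\psi)|\le C_1\|\psi\|_{(r)},\qquad\|\chi^R\|_{(r)}\le C_1.\tag{5.1}$$

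**Theorem 5.1.** *If $\psi\in\mathcal G_R$ and $m(\psi)=0$, then $\|\psi\|_{(r)}\le C(r/R)^c\|\psi\|_{(R)}$ for $1\le r\le R$.*

The proof is a Doeblin-type argument in the cone of increasing functions. It needs two lemmas.

**Lemma 5.2.** *If $\psi\in\mathcal G_{4r}$ takes values in $[0,1]$, then $\psi_r$ is a difference of two increasing functions of $\pi_r$, each of oscillation at most $C$.*

*Proof.* Define the variation of a function of $\pi_r$ as the supremum, over increasing chains of partitions, of the sum of its absolute increments. By the Jordan decomposition, it suffices to bound the variation of $\psi_r$.

Let $\omega'$ be the configuration outside $\Lambda_{2r}$. Set
$$u_{\omega'}(\pi)=\phi[\pi_r=\pi\mid\omega']\,/\,\phi^0_{\Lambda_{2r}}[\pi_r=\pi],$$
and let $\bar u$ be its mean over $\omega'$. Both functions are increasing in $\pi$, and both lie in $[c,C]$ by Lemma 2.1. So $u_{\omega'}/\bar u$ has supremum and variation at most $C$. By Bayes' formula,
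$$\psi_r(\pi)=\int\frac{u_{\omega'}(\pi)}{\bar u(\pi)}\,\phi[\psi\mid\omega',\pi_r=\pi]\,d\phi(\omega').$$

Let $n$ be the number of clusters of $\omega'$ in $\Lambda_{4r}\setminus\Lambda_{2r}$ that cross this annulus. Let $n-k$ be the number of classes into which $\pi_{2r}$ joins them. Given $\omega'$, the value of $\psi$ depends only on these classes. Hence both $k$ and $k+\psi$ are increasing in $\pi_{2r}$. It follows that $\phi[\psi\mid\omega',\pi_r=\cdot\,]$ has variation at most $2n+1$.

Finally, $\phi[n]\le C$. Indeed, explore the clusters of the annulus one by one. By RSW, the conditional probability of finding another crossing cluster is always at most $1-c$. ∎

**Lemma 5.3.** *For $A,\varepsilon>0$ there is $t=t(A,\varepsilon)\in(0,\varepsilon]$ such that the following holds for large $R=200r$. If $\psi$ is an increasing function of $\pi_R$ with $\|\psi\|_{(R)}\le A$ and $\|\psi\|_{(r)}\ge\varepsilon$, then*
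$$\psi_r=\psi'+t\chi^R_r+u,$$
*where $\psi'$ is an increasing function of $\pi_r$ and $\|u\|_{(r)}\le\varepsilon t$.*

*Proof.* Recall that $\alpha_R\asymp\Delta(R)\asymp\Delta(r)$. Apply Proposition 4.1 to $\Delta(R)(\psi-\min\psi)/A$. It gives $c'=c'(A,\varepsilon)>0$ such that, for $\pi\le\pi'$,
$$\chi^R_r(\pi')-\chi^R_r(\pi)\ge\varepsilon/\Delta(r)\quad\Longrightarrow\quad\psi_r(\pi')-\psi_r(\pi)\ge c'/\Delta(r).$$
Take $t=\min(\varepsilon,c'/C_1)$ and $f=\psi_r-t\chi^R_r$. Then $f(\pi')-f(\pi)\ge-\varepsilon t/\Delta(r)$ for all $\pi\le\pi'$. The function $\psi'(\pi')=\max_{\pi\le\pi'}f(\pi)$ has the required properties. ∎

*Proof of Theorem 5.1.* By iteration and (5.1), it suffices to find $K$ such that $\|\psi\|_{(R/K)}\le\frac12$ whenever $R$ is large, $m(\psi)=0$ and $\|\psi\|_{(R)}\le1$.

Put $R_i=200^{-i}R/4$. By Lemma 5.2, $\psi_{R_0}=\psi^+-\psi^-$, where $\psi^\pm$ are increasing and $\|\psi^\pm\|_{(R_0)}\le C$. They have a common value $m_0=m(\psi^\pm)\in[0,C]$.

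Let $\varepsilon\in(0,1)$ and $t=t(A,\varepsilon)$, with $A$ fixed below. Suppose we have applied Lemma 5.3 successively $i$ times to each of $\psi^\pm$, with $it\le m_0$. Then
$$\psi^\pm_{R_i}=\psi^{\pm,i}+t\sum_{j<i}\chi^{R_j}_{R_i}+u^{\pm,i},\qquad\|u^{\pm,i}\|_{(R_i)}\le C_1\varepsilon m_0,\tag{5.2}$$
with $\psi^{\pm,i}$ increasing. By (5.1),
$$\|\psi^{\pm,i}\|_{(R_i)}\le A,\qquad|m(\psi^{\pm,i})-(m_0-it)|\le C_2\varepsilon,$$
for constants $A$ and $C_2$ that do not depend on $\varepsilon$, $t$ or $i$. This fixes $A$.

As long as $m_0-it\ge(C_1+C_2+1)\varepsilon$, we have $m(\psi^{\pm,i})\ge C_1\varepsilon$. Then $\|\psi^{\pm,i}\|_{(R_{i+1})}\ge\varepsilon$, and the lemma applies again. After at most $C/t$ steps we reach an $i$ with $m(\psi^{\pm,i})\le C\varepsilon$.

Now let $\varepsilon_1\le1/(2C_1)$. If $\|\psi^{\pm,i}\|_{(R_{i+1})}\ge\varepsilon_1$, then Lemma 5.3 gives $m(\psi^{\pm,i})\ge t(A,\varepsilon_1)/2$, because $m\ge0$ on increasing functions. This is impossible if $\varepsilon$ is small enough in terms of $\varepsilon_1$.

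The sums in (5.2) cancel in $\psi^+-\psi^-$. Hence $\|\psi\|_{(r)}\le C(\varepsilon_1+\varepsilon)$ for all $r\le R_{i+1}$. Choose $\varepsilon_1$, and then $\varepsilon$, so that this is at most $\frac12$. ∎

We can now replace an edge by the isotropic observable. A bar denotes centring under $\phi$.

**Corollary 5.4.** *Let $r$ be large, let $10r\le R\le N$, and put $a=\alpha_N/\operatorname{Cov}_\phi(G^r,G^N)$. Then $0<a\le C\Delta(r)$, and*
$$\big\|\Pi_R(\bar{\mathsf e}_0-a\bar G^r)\big\|_{L^1(\phi)}\le C(r/R)^c\Delta(R).$$

*Proof.* By Lemma 2.2(a) and (5.1),
$$1/a=\operatorname{Cov}(G^r,\chi^N)\ge c\operatorname{osc}\chi^N_r\ge c/\Delta(r).\tag{5.3}$$
Let $\psi\in\mathcal G_R$ with $|\psi|\le1$, and put $\psi'=\psi-m(\psi)\chi^N$. Then $m(\psi')=0$ and $\|\psi'\|_{(R)}\le C\Delta(R)$. By the choice of $a$, we have $\operatorname{Cov}(\mathsf e_0-aG^r,\chi^N)=0$. Theorem 5.1 therefore gives
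$$|\operatorname{Cov}(\mathsf e_0-aG^r,\psi)|=a|\operatorname{Cov}(G^r,\psi')|\le Ca\operatorname{osc}\psi'_{10r}\le C(r/R)^c\Delta(R).\qquad∎$$

## 6. Proof of Theorem 3

Write $N=N_k$, $p=p_k$ and $h=h(p)$. In this section constants may depend on $\lambda$. For large $k$ we have $|h|N^2\Delta(N)\le C$.

Fix an angle $\theta$ and **draw the lattice as $e^{i\theta}N^{-1}\mathbb Z^2$.** No estimate or choice below depends on $\theta$. Fix $X\in C(\mathcal H)$ with $|X|\le1$, fix $\varepsilon>0$, and let $\rho$ be given by (H).

### Step 1: restriction to a bounded region

Let $\Omega=[-M,M]^2$ with $M$ an integer. Let $\mu_\Omega\propto\exp(h\sum_{x\in\Omega}\mathsf e_x)\,\phi$.

Inside the disc of radius $M/2$, both $\mu_\Omega$ and $\phi_p$ are mixtures of FK measures with parameter $p$. If $p\le p_c$, critical RSW and monotonicity give a dual circuit around the disc of radius $1/\rho$ with probability at least $1-C(\rho M)^{-c}$, even under wired boundary conditions. If $p\ge p_c$, the same holds for open circuits under free boundary conditions.

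The usual coupling from the outside makes the configurations agree inside such a circuit. By (H), for large $M$,
$$|\phi_p[X]-\mu_\Omega[X]|\le2\varepsilon .$$

### Step 2: restriction to a Cantor set

Put $s_j=2^{-j^4}$. A *cell of level $j$* is a square of the grid $s_j\mathbb Z^2$. Its *block* is the set of edges in the concentric square of side $(1-j^{-2})s_j$. Its *core* is the concentric square of side $(1-2j^{-2})s_j$.

Fix a large $j_0$ and retain all cells of level $j_0$ in $\Omega$. The *children* of a retained cell are the cells of the next level contained in its core, and they are retained too. From now on, "cell" means retained cell.

Let $\mathcal K$ be the set of points that lie in a cell of every level. Level $j$ removes a fraction $O(j^{-2})$ of the area, so $|\Omega\setminus\mathcal K|\le CM^2/j_0$.

Let $n$ be the largest integer with $s_{n+1}N\ge1$. Then $2^{4n^3}\le s_nN\le2^{Cn^3}$. Let $\mathcal K_N$ be the set of vertices in the cores of level $n$. As $N\to\infty$, the measure $N^{-2}\sum_{x\in\mathcal K_N}\delta_x$ converges weakly to Lebesgue measure on $\mathcal K$. Define
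$$\mu_{\mathcal K}\propto\exp\Big(h\sum_{x\in\mathcal K_N}\mathsf e_x\Big)\phi .$$

To pass from $\mu_\Omega$ to $\mu_{\mathcal K}$, we switch off $h$ on at most $CM^2N^2/j_0$ edges. Take three square grids of mesh $\rho/2$, shifted diagonally by thirds of the mesh. Every edge is at distance at least $c\rho$ from the lines of one of these grids. Assign it to that grid, and switch off the three classes of edges in turn.

While treating one class, replace $X$ by a function $X'$ of the partitions in the squares of its grid. By (H), we can do this with $|X'|\le1$ and $|X-X'|\le\varepsilon$. Along the linear interpolation, Lemma 3.2 gives $|\operatorname{Cov}(\omega_e,X')|\le C\rho^{-2}\Delta(N)$ for each edge $e$ of the class. Therefore, for large $j_0$,
$$|\mu_\Omega[X]-\mu_{\mathcal K}[X]|\le6\varepsilon+CM^2\rho^{-2}/j_0\le7\varepsilon .$$

### Step 3: an exact recursion

All norms in Steps 3 and 4 are in $L^1(\phi)$. For a cell $S$, let $\Pi_S$ be conditional expectation given the partition of its block. Define
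$$W_S=\exp\Big(h\sum_{x\in\mathcal K_N\cap S}\mathsf e_x\Big),\qquad f_S=\frac{\Pi_SW_S}{\phi[W_S]}-1,\qquad\ell_S=h\sum_{x\in\mathcal K_N\cap S}\Pi_S\bar{\mathsf e}_x .$$
Let $T$ range over the children of $S$. Then $\ell_S=\sum_T\Pi_S\ell_T$. Applying (2.2) to each child gives $f_S=\mathcal R((f_T)_T)$, where
$$\mathcal R((u_T)_T)=\frac{\Pi_S\prod_T(1+u_T)}{\phi[\prod_T(1+u_T)]}-1 .$$

The size of the perturbation at level $j$ is measured by
$$\gamma_j=s_j^2\,\Delta(s_jN)/\Delta(N).$$
By (B), $\gamma_j\le C2^{-cj^4}$ and $\gamma_{j+1}\le C\gamma_j$.

Let $S$ have level $j$. Its core is at lattice distance at least $cj^{-2}s_jN$ from the boundary of its block. So (3.1) and Lemma 3.1 give $\|\ell_S\|\le Cj^4\gamma_j$. The cell has at most $(s_j/s_{j+1})^2\le2^{Cj^3}$ children. For mean-zero functions $u_T$ of their blocks, the same two results give
$$\Big\|\sum_T\Pi_Su_T\Big\|\le Cj^4\frac{\gamma_j}{\gamma_{j+1}}\max_T\|u_T\|.\tag{6.1}$$

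Each child's block is separated from the boundary of its cell by a margin of relative width $cj^{-2}$. By Lemma 2.1, for any set of children,
$$\Big\|\prod u_T\Big\|\le\prod\big(e^{Cj^2}\|u_T\|\big).$$
Write $\mathcal R(u)=\sum_T\Pi_Su_T+\mathcal N(u)$, so that $\mathcal N(0)=0$. Suppose that $\|u_T\|,\|u'_T\|\le Cj^4\gamma_{j+1}$. Since $2^{Cj^3}\gamma_{j+1}$ is small for large $j_0$, expanding the products gives
$$\|\mathcal N(u)-\mathcal N(u')\|\le2^{Cj^3}\gamma_{j+1}\max_T\|u_T-u'_T\|.$$
Together with (6.1), this yields
$$\frac{\|\mathcal R(u)-\mathcal R(u')\|}{\gamma_j}\le Cj^4\max_T\frac{\|u_T-u_T'\|}{\gamma_{j+1}},\qquad\frac{\|\mathcal R((\ell_T)_T)-\ell_S\|}{\gamma_j}\le2^{-cj^4}.\tag{6.2}$$

Call a family $(u_S)$ of mean-zero block functions at level $j$ *controlled* if $\|u_S-\ell_S\|\le2^{-j^2}\gamma_j$ for every $S$. For $j\ge j_0$ we have $Cj^42^{-(j+1)^2}+2^{-cj^4}\le2^{-j^2}$. By (6.2), **$\mathcal R$ maps controlled families to controlled families.**

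At level $n$, the exponent in $W_S$ is at most $C|h|(s_nN)^2\le2^{Cn^3}\gamma_n$ in absolute value. Taylor's formula gives $\|f_S-\ell_S\|\le2^{Cn^3}\gamma_n^2$. Thus, for large $N$, the family $(f_S)$ is controlled at level $n$, and hence at all levels.

### Step 4: replacing edges by crossing events

Fix $J>j_0$, take $N$ so large that $n>J$, and put $r=s_{J+1}N$. Let $a$ be as in Corollary 5.4. For a cell $S$ of level $J$, define
$$F_S=ha\sum_{x\in\mathcal K_N\cap S}\bar G^r_x,\qquad f'_S=\Pi_SF_S,$$
where $r$ is measured in lattice units. The function $F_S$ depends only on the block of $S$. For large $J$, pointwise,
$$|F_S|\le C(s_J/s_{J+1})^2\gamma_{J+1}\le\tfrac12 .$$
Corollary 5.4 with $R=cJ^{-2}s_JN$ gives
$$\|f'_S-\ell_S\|\le CJ^4\gamma_J\,(J^22^{-4J^3})^c\le2^{-J^2}\gamma_J .$$
So $(f_S')$ is controlled at level $J$.

Define $f'_S$ at the levels $j_0\le j<J$ by applying $\mathcal R$. Both families remain controlled. By (6.2), at level $j_0$,
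$$\|f_S-f'_S\|\le2\cdot2^{-J^2}(CJ^4)^J\gamma_{j_0}.\tag{6.3}$$
This tends to $0$ as $J\to\infty$, uniformly in large $N$.

Let $\mu_J\propto\prod_S(1+F_S)\,\phi$, where the product is over the cells of level $J$. Consider the $\sigma$-field generated by the partitions of the blocks of level $j_0$ and by the edges outside these blocks. By (2.2), the densities of $\mu_{\mathcal K}$ and $\mu_J$ on this $\sigma$-field are proportional to $\prod(1+f_S)$ and $\prod(1+f'_S)$, with products over level $j_0$.

These products have a fixed number of factors, each nonnegative with mean one. By Lemma 2.1, their means are bounded below, and their $L^1$ distance is at most $C(M,j_0)\max\|f_S-f'_S\|$. We may assume $2s_{j_0}\le\rho$. Then (6.3) and (H) give, for large $J$,
$$|\mu_{\mathcal K}[X]-\mu_J[X]|\le3\varepsilon .$$

### Step 5: passage to the limit

Keep $M,j_0,J$ fixed, put $s=s_{J+1}$, and let $k\to\infty$. By (D), the critical law on $e^{i\theta}N^{-1}\mathbb Z^2$ converges to $\mathbb P_0$ for every $\theta$. Since $G$ is an average over all rotations, the lattice function $G^r_x$ is the continuous function $G^s_x$ on $\mathcal H$, whatever $\theta$ is. Moreover,
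$$hN^2a=\frac{hN^2\alpha_N}{\operatorname{Cov}_\phi(G^r,G^N)}\longrightarrow b:=\frac{\lambda}{\operatorname{Cov}_{\mathbb P_0}(G^s,G^1)},$$
and the last denominator is positive by (5.3).

By joint continuity and compactness, the Riemann sums $F_S$ converge uniformly on $\mathcal H$. Hence $\mu_J[X]\to\mathbb E_0[XW]/\mathbb E_0[W]$, where
$$W=\prod_{S\text{ of level }J}\Big(1+b\int_{\mathcal K\cap S}\big(G^s_z-\mathbb E_0[G^s]\big)\,dz\Big).$$
Collecting the errors,
$$\limsup_{k\to\infty}\Big|\phi_{p_k}\big[X(e^{i\theta}N_k^{-1}\omega)\big]-\frac{\mathbb E_0[XW]}{\mathbb E_0[W]}\Big|\le12\varepsilon .$$
The ratio depends only on $\mathbb P_0,\lambda,X$ and $\varepsilon$. As $\varepsilon$ is arbitrary, $\phi_{p_k}[X(e^{i\theta}N_k^{-1}\omega)]$ converges to a limit that depends only on $\mathbb P_0$, $\lambda$ and $X$. In particular, the limit does not depend on $\theta$. This proves part 1.

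For part 2, let $t\ge1$ and apply Theorem 5.1 to $\chi^{tN}-\chi^N$. With (5.3), this gives, for small $s$ and large $N$,
$$\frac{\operatorname{Cov}_\phi(G^{sN},G^{tN})}{\operatorname{Cov}_\phi(G^{sN},G^N)}=\frac{\alpha_{tN}}{\alpha_N}\,\big(1+O(s^c)\big).$$
The left side converges as $N\to\infty$. Letting $s\to0$ shows that $\alpha_{tN}/\alpha_N$ converges. The limit is multiplicative in $t$, and by (B) it lies between $ct^{-2+c}$ and $Ct^{-c}$. So it equals $t^{-\iota}$ with $\iota\in(0,2)$. Scale covariance follows by applying part 1 at scale $tN$. ∎

## 7. Proofs of Theorems 2 and 1

We return to lattice units. Let $p<p_c$ be near $p_c$, write $L=L(p)$, and let $B(x,r)$ denote a Euclidean disc. We first note that
$$\phi_p[B(x,2L)\leftrightarrow B(y,2L)]\le Ce^{-\tau_p(x-y)}.\tag{7.1}$$
By (C), we may assume that $x,y\in\mathbb Z^2$ are at distance at least $20L$, at the price of replacing $2L$ by $3L$. Call the resulting probability $u$. Glue $n$ translates of the event using open circuits around the discs. By RSW and FKG, $\phi_p[0\leftrightarrow n(y-x)]\ge c_p(cu)^n$. Letting $n\to\infty$ gives (7.1).

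**Proof of Theorem 2.** Pass to a further subsequence along which the critical laws converge and $h(p_k)N_k^2\alpha_{N_k}\to\lambda\in[-\infty,\infty]$. If $\lambda$ is finite, apply Theorem 3.

If $\lambda=-\infty$, we claim that the limit crosses no quad. By monotonicity we may assume $p_k\to p_c$. Then $N_k/L(p_k)\to\infty$ by (B) and (C), and the claim follows from (7.1) and a union bound. If $\lambda=+\infty$, duality shows that the limit crosses every quad. Both limits are rotationally invariant. ∎

**Proof of Theorem 1.** Let $\tau_*=\min_{|u|=1}\tau_p(u)$. Fix a large $K$ and put
$$P=\phi_p[B(0,L)\leftrightarrow\partial B(0,KL)].$$
We bound $\tau_*$ from below and every $\tau_p(u)$ from above in terms of $P$.

*Lower bound.* We use a coarse-graining as in [CIV]. Put $K'=K+K^{2/3}$, and consider an open path from $0$ to a distant point $z$. Set $x_0=0$. Given $x_i$, let $x_{i+1}$ be the point of $L\mathbb Z^2$ nearest to the last point of the path in $B(x_i,K'L)$.

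This defines $x_0,\dots,x_n$ with $n=\lfloor|z|/((K'+1)L)\rfloor-1$. There are at most $(CK^2)^n$ possible sequences. Let
$$U_i=B(x_i,KL)\setminus\bigcup_{j<i}\operatorname{int}B(x_j,K'L).$$
Let $E_i$ be the event that $B(x_i,L)$ is connected to $\partial B(x_i,KL)$ in $U_i$. All the events $E_i$ with $i<n$ occur, and the sets $U_i$ are at mutual distance at least $K^{2/3}L$.

Let $U_i^+$ be the $\frac12K^{2/3}L$-neighbourhood of $U_i$. A path from $U_i$ to $\partial U_i^+$ must cross one of at most $CK^{2/3}$ fixed annuli of size $cK^{2/3}L$ lying in $U_i^+\setminus U_i$. Under $\phi^1_{U_i^+,p}$, given the edges of $U_i$, none of them is crossed with probability at least $e^{-CK^{2/3}}$. This follows from critical RSW, monotonicity in $p$ and FKG.

When none is crossed, exploring the cluster of $\partial U_i^+$ leaves free boundary conditions around $U_i$. Hence
$$\phi^1_{U_i^+,p}[E_i]\le e^{CK^{2/3}}\phi_p[E_i]\le e^{CK^{2/3}}P .$$
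It follows that $\phi_p[0\leftrightarrow z]\le(CK^2e^{CK^{2/3}}P)^n$. Therefore
$$(K'+1)L\tau_*\ge\log(1/P)-CK^{2/3}.\tag{7.2}$$

*Upper bound.* Take any $p_k\nearrow p_c$ and any unit vectors $u_k\to u$. Along a subsequence, the law of $L(p_k)^{-1}\omega$ converges to some $\mathbb P$, and $P\to P_\infty$. By RSW, $P_\infty>0$. By Theorem 2, $\mathbb P$ is rotationally invariant.

For $v$ in a $1/K$-net of the unit circle, consider the rectangle
$$\{z:1\le\langle z,v\rangle\le K-1,\ |\langle z,iv\rangle|\le K\}.$$
Cover each of its two sides orthogonal to $v$ by $O(K)$ unit segments, and mark one segment on each of these sides. This produces at most $CK^3$ quads. Every path from $B(0,1)$ to $\partial B(0,K)$ crosses one of them. As crossing events are closed, one of these quads has $\mathbb P$-crossing probability at least $P_\infty/(CK^3)$.

Rotate this quad so that the vector joining the midpoints of its marked sides points in direction $u$. This vector has length at least $K-2$, and the crossing probability is unchanged. For large $k$, a slightly easier quad is then crossed by $L^{-1}\omega$ with probability at least $P_\infty/(2CK^3)$. By (7.1) and (C),
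$$\limsup_k\,(K-2)L\,\tau_{p_k}(u_k)\le\log(1/P_\infty)+C\log K.\tag{7.3}$$

*Conclusion.* Since $L\tau_*\ge c$, the bounds (7.2) and (7.3) give
$$\limsup_k\ \tau_{p_k}(u_k)/\tau_*\le1+CK^{-1/3}.$$
The sequences and $K$ were arbitrary, so $\max_{|u|=1}\tau_p(u)/\tau_*\to1$ as $p\nearrow p_c$. This is the statement for $\xi_p$.

Finally, $1/\zeta_p(\theta)$ lies between $\tau_*$ and $\max_{|u|=1}\tau_p(u)$. The Wulff crystal lies between the two centred discs with these radii. The remaining statements follow. ∎
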